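# The KPZ equation on a circle from the periodic KPZ fixed point

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the stationary KPZ equation on a circle of length $L$. For every $L$ and every time, we express the density of the height through the Fredholm determinant that describes periodic TASEP in the relaxation time scale. Explicit differential operators applied to this determinant give a series in $L^{-1/2}$. We prove that the Borel transform of the series is entire and that its Borel sum is the exact density. This yields the complete expansion of the one-point law around the periodic KPZ fixed point, with a first correction of order $L^{-3/2}$ in closed form. The proof is an asymptotic analysis of the Bethe ansatz for periodic ASEP that applies to every asymmetry.

## 1. Introduction

A model of the Kardar–Parisi–Zhang (KPZ) class with period $L$ feels its finite size at times of order $L^{3/2}$, the relaxation time scale. For the totally asymmetric simple exclusion process (TASEP), the one-point limit laws in this scale were found by Prolhac [P1], Baik and Liu [BL1], and Liu [Li]. Multi-point laws and general initial conditions were treated in [BL2, BL3, BLL, MR]. The limit is called the periodic KPZ fixed point.

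These works use the fact that the Bethe equations of TASEP decouple once a single parameter is fixed. This fails for the partially asymmetric process (ASEP), and hence for its weakly asymmetric limit, the KPZ equation. Our aim is to carry the exact theory over to these two models. For stationary initial data we prove the following.

1. For every length and time, the one-point density of the KPZ equation on a circle is the Borel sum of an explicit series built from the relaxation time formula of TASEP; see Theorem 3.1.
2. The same series is the complete asymptotic expansion in the relaxation time scale. Its terms of order $L^{-1/2}$ and $L^{-1}$ vanish, and we evaluate the next term; see Corollary 3.2.
3. For half-filled periodic ASEP we obtain a finite-time formula with an exponentially small error. It gives a local limit theorem, and a comparison with TASEP that is uniform in the asymmetry; see Theorem 3.3.

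On the line, the one-point law of the KPZ equation was computed in [ACQ, SS], and for stationary data in [IS, BCFV]. On the circle, Brunet and Derrida [BD] derived the long-time cumulants by replicas, and variance estimates were proved in [DGK]. For periodic ASEP, the Bethe ansatz goes back to Gwa and Spohn [GS], and contour integral formulas appear in [LSW]. Aggarwal, Corwin and Schmid [ACS] proved that periodic ASEP converges to the periodic KPZ fixed point. Their gluing method uses no periodic formulas, and they point out that the Bethe roots had been analyzed only for TASEP and two close relatives. The missing asymptotics of the ASEP overlaps are also discussed in [P4, §3.3.3].

We now describe the method. Let $q$ be the ratio of the two jump rates on a ring of $2N$ sites. For fixed $q$, highly excited solutions of the Bethe equations are hard to control. We therefore solve the equations only near $q=0$, and use them to compute Taylor coefficients in $q$. Two facts make this sufficient.

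- In a suitable time unit, the stationary distribution of the height is a bounded analytic function of $q$ in the unit disk, uniformly in the size and the time.
- The coefficients of order up to $y\sqrt N$ involve only Fourier modes of bounded rescaled frequency. The interaction between the roots then grows at most exponentially, and the cubic decay of the TASEP weights dominates it.

The partial sums of the Taylor coefficients converge, and their limit is the Borel transform in the variable $y$.

Several ingredients are known. The Wronskian form of the Bethe equations is due to Pronko and Stroganov [PS]. Prolhac developed it for ASEP, and also studied the ASEP spectral curve and product formulas for overlaps [P2, P3, P4]. We use the Gaudin–Korepin norm formula [GMW, Ko] and Lagrange–Good inversion [Go]. The splitting of the generator in Lemma 4.1 is standard for real $q$; see for example [QS].

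Stationarity is essential for the bound in the unit disk. We do not treat deterministic initial conditions or multi-point laws.

Section 2 defines the models and Section 3 states the results. Sections 4 and 5 derive the ASEP formula. Section 6 contains the uniform estimates, and Section 7 completes the proofs.

## 2. The models

Throughout, $\tau>0$ is fixed and $\gamma\in[0,1]$.

Let $\mathcal Z$ be the Itô solution of
$$\partial_T\mathcal Z=\tfrac12\partial_X^2\mathcal Z+\mathcal Z\dot{\mathcal W},\qquad X\in\mathbb R/L\mathbb Z,$$
where $\dot{\mathcal W}$ is space-time white noise. We take $\log\mathcal Z(0,\cdot)$ to be an independent standard Brownian bridge on $[0,L]$. Then $\log \mathcal Z$ is the stationary solution of the KPZ equation. Set
$$H_L=\frac{\log\mathcal Z(T,\gamma L)+T/24}{\sqrt L},\qquad T=2\tau L^{3/2}.$$
Every space-time point with $T>0$ has this form.

Next consider ASEP with $N\ge4$ particles on $\mathbb Z/2N\mathbb Z$, started from the uniform distribution. Particles jump right at rate $1/(1-q)$ and left at rate $q/(1-q)$, where $0\le q<1$. For $0\le j\le 2N$ the height is
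$$\mathbf h(j,t)=2J_0(t)+j-2\,\#\{\text{particles in }[1,j]\text{ at time }t\},$$
where $J_0(t)$ is the net number of jumps from $0$ to $1$. We use the scaling
$$\varepsilon=(2N)^{-1/2},\qquad t=2\tau\varepsilon^{-3},\qquad j=\gamma\varepsilon^{-2},\qquad H^N=\varepsilon\big(t/2-\mathbf h(j,t)\big).$$
On the lattice, $\gamma$ is rounded down so that $j$ is an integer. The possible values of $H^N$ are
$$x_n=\varepsilon(t/2-j-2n),\qquad n\in\mathbb Z .$$

**Theorem 2.1 (Weakly asymmetric limit [BG, CT]).** *Fix $\beta>0$ and let $q=e^{-2\varepsilon\beta}$. As $N\to\infty$, $H^N$ converges in law to $H_L$ with $L=\beta^2$.*

This is the Bertini–Giacomin theorem on a circle. The periodic case is [CT, Theorem 1.1], which is written for unit circumference; another circumference changes only constants. Our initial condition is covered by conditioning, since the random walk bridge converges in a Hölder norm.

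We record the normalization. The Gärtner transform $\exp(-\varepsilon\beta\mathbf h+t\tanh(\varepsilon\beta/2))$ converges to the solution of
$$\partial_\tau Z=\beta^{-1}\partial_\gamma^2Z+\sqrt{2\beta}\,Z\dot{\mathcal W},$$
which has the law of $\mathcal Z(2\beta^3\tau,\beta^2\gamma)$. The logarithm of the transform is $\beta H^N-\tau\beta^3/12+o(1)$.

## 3. One-point distributions

### 3.1 Statements

The functions $\mathcal T=\mathcal T^0$ and $\mathcal T^\varepsilon$ are defined in Section 3.2. The commuting operators $D_n$ and $\mathcal D_p$ are defined in Section 3.3. With $\zeta$ the Riemann zeta function, define $a_n(x)=a_n(x;\tau,\gamma)$ by the identity of formal power series
$$\sum_{n\ge0}a_n(x)\,s^n=\exp\Big(\sum_{n\ge3}\frac{\zeta(n)}{n}\,s^nD_n\Big)\mathcal T. \tag{3.1}$$
Each $a_n$ is a finite combination of derivatives of $\mathcal T$.

**Theorem 3.1 (Finite-time formula for the KPZ equation).** *The series*
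$$b(x,y)=\sum_{n\ge0}a_n(x)\frac{y^n}{n!}$$
*defines an entire function on $\mathbb C^2$ that grows at most polynomially on $\mathbb R\times[0,\infty)$. For every $L>0$, the random variable $H_L$ has the smooth density*
$$f_L(x)=\sqrt L\int_0^\infty e^{-\sqrt L\,y}\,b(x,y)\,dy. \tag{3.2}$$

The function $b$ does not depend on $L$. Its first coefficient $a_0$ is the density of the stationary relaxation time law $\mathbb F_{\rm uniform}$ of [Li] and [BL3, Theorem 12.1].

**Corollary 3.2 (Relaxation time expansion).** *For every $M\ge 3$, as $L\to\infty$ and locally uniformly in $x$,*
$$f_L(x)=a_0(x)+\sum_{n=3}^{M-1}a_n(x)L^{-n/2}+O(L^{-M/2}).$$
*The first correction is*
$$a_3=2\zeta(3)\Big(\partial_x\,x\,\partial_x+\tfrac13\partial_x^3+3\tau\,\partial_x\partial_\tau+\partial_\tau+4\tau\,\partial_\gamma^2\Big)a_0. \tag{3.3}$$

For a power series in $q$, let $[\,\cdot\,]_{\le N}$ denote the sum of its terms of degree at most $N$.

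**Theorem 3.3 (Periodic ASEP).**

(a) *For all $q\in[0,1)$ and $x=x_n$,*
$$\left|\,\mathbb P_q(H^N=x)-2\varepsilon\Big[\exp\Big(\sum_{r\ge1}\frac{q^r}{r(1-q^r)}\mathcal D_{2\varepsilon r}\Big)\mathcal T^\varepsilon\Big]_{\le N}\right|\le\frac{q^{N+1}}{1-q}.$$

(b) *For fixed $q\in[0,1)$, uniformly for $x=x_n$ in a compact set,*
$$\frac{\mathbb P_q(H^N=x)}{2\varepsilon}=\frac{\mathbb P_0(H^N=x)}{2\varepsilon}+O(N^{-3/2})=a_0(x)+o(1).$$

(c) *For $f\in C_c^2(\mathbb R)$ there is a constant $C$ such that, for all $N\ge 4$ and all $q\in(0,1)$,*
$$|\mathbb E_qf(H^N)-\mathbb E_0f(H^N)|\le C\,\big(\sqrt N\,|\log q|\big)^{-3}.$$

### 3.2 Definition of $\mathcal T$ and $\mathcal T^\varepsilon$

Let $\varepsilon=(2N)^{-1/2}$ or $\varepsilon=0$. At $\varepsilon=0$, every expression below stands for its limit. Set
$$W(w)=(\cosh\varepsilon w)^{1/\varepsilon^2},\qquad \Phi(w)=\tau\,\frac{\varepsilon w-\tanh\varepsilon w}{\varepsilon^3}+\gamma\log W(w)-xw .$$
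At $\varepsilon=0$ these are $W=e^{w^2/2}$ and $\Phi=\tau w^3/3+\gamma w^2/2-xw$. Let $I_\varepsilon$ be the segment from $-\pi \mathrm i/(2\varepsilon)$ to $\pi \mathrm i/(2\varepsilon)$.

Fix $z$ with $|z|=e^{-1}$. The solutions of $zW(w)=1$, taken modulo $\pi\mathrm i/\varepsilon$, are simple and lie off the imaginary axis. A *state* $\sigma$ consists of a set $\{\xi_1,\dots,\xi_d\}$ of solutions with negative real part and a set $\{\eta_1,\dots,\eta_d\}$ of solutions with positive real part, where $d\ge0$.

We deform these data by two functions $\varphi$ and $\psi$. Put
$$\Lambda=\log(zW)+\psi,\qquad \varrho=\log(1-e^{\Lambda})\quad\text{on }I_\varepsilon,$$
and let $\xi_i,\eta_i$ move with $\psi$ as solutions of $e^\Lambda=1$. Define
$$\mu(f)=\sum_{i=1}^d\big(f(\eta_i)-f(\xi_i)\big)-\int_{I_\varepsilon}f'(w)\varrho(w)\frac{dw}{2\pi\mathrm i},$$
$$h(v)=-\operatorname{sgn}(\operatorname{Re}v)\int_{I_\varepsilon}\varepsilon\coth\big(\varepsilon(w-v)\big)\,\varrho(w)\frac{dw}{2\pi\mathrm i},$$
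$$S=2\varepsilon\sum_{p\in2\varepsilon\mathbb N}p\,\hat\varrho(p)\hat\varrho(-p),\qquad\hat\varrho(p)=\int_{I_\varepsilon}e^{-pw}\varrho(w)\frac{dw}{2\pi \mathrm i}.$$
Here $\mathbb N=\{1,2,\dots\}$, and at $\varepsilon=0$ the sum defining $S$ is an integral over $p>0$. The weight of the state is
$$\omega_\sigma=-K_\varepsilon\Big(\frac{\sinh\varepsilon\mu(w)}{\varepsilon}\Big)^2C_\sigma\,e^{\mu(\Phi+\varphi)},$$
where $K_\varepsilon=2\varepsilon4^N/\binom{2N}N$, $K_0=\sqrt{2\pi}$, and
$$C_\sigma=e^S\det\Big[\frac{\varepsilon}{\sinh\varepsilon(\eta_i-\xi_k)}\Big]^2\,\prod_{i=1}^d\frac{e^{2h(\xi_i)+2h(\eta_i)}}{\Lambda'(\xi_i)\Lambda'(\eta_i)}. \tag{3.4}$$
Finally,
$$\mathcal T^\varepsilon=\oint_{|z|=e^{-1}}\sum_\sigma\omega_\sigma\,\frac{dz}{2\pi\mathrm i z^2}. \tag{3.5}$$

Take $\varepsilon=0$ and $\varphi=\psi=0$, and use the notation of [BL3, §6]. Expanding $\varrho$ in powers of $z$ gives $S=2B(z)$, and shows that the integral in $\mu(\Phi)$ contributes $xA_1(z)+\tau A_2(z)$. By the Cauchy–Binet formula and the symmetry $w\mapsto-w$, the sum $\sum_\sigma C_\sigma e^{\mu(\Phi)}$ is the one-point integrand $\mathrm C_{\rm step}(z)\det(I-\mathrm K^{\rm step})$. Multiplication by $\mu(w)$ acts as $-\partial_x$, so $a_0=\partial_x\mathbb F_{\rm uniform}$.

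### 3.3 Definition of the operators

For an entire function $f$ of exponential type, let $\partial_f$ and $\delta_f$ be the derivatives with respect to $\varphi$ and $\psi$ in the direction $f$. Products of these operators act under all sums and integrals, and the result is evaluated at $\varphi=\psi=0$. Thus $\partial_f$ inserts a factor $\mu(f)$, on which the $\delta$'s also act. Convergence is proved in Section 6. Set
$$\mathcal D_p=\partial_{e^{pw}}\,\delta_{e^{-pw}}-\partial_{e^{-pw}}\,\delta_{e^{pw}}-\partial_{e^{pw}}\,\partial_{e^{-pw}}-2\big(e^{p\partial_w}-1\big)=\sum_{n\ge1}\frac{p^n}{n!}D_n. \tag{3.6}$$
Here $\partial_w$ means $\partial_f$ with $f(w)=w$, so $e^{p\partial_w}$ inserts $e^{p\mu(w)}$. Since $\mu(1)=0$, we have
$$D_2=0,\qquad D_3=6\,\partial_w\delta_{w^2}-6\,\partial_{w^2}\delta_w+2\,\partial_{w^3}\delta_1-2\,\partial_w^3 .$$

## 4. A Bethe ansatz formula near $q=0$

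### 4.1 Analyticity in $q$

A configuration is a tuple $1\le s_1<\dots<s_N\le2N$. Let $R$ and $R'$ be the matrices of allowed right and left jumps. A jump from $2N$ to $1$ has weight $g\ne0$, the reverse jump has weight $g^{-1}$, and all other jumps have weight $1$. Let $\mathsf N$ be the diagonal matrix that counts the allowed right jumps; it also counts the allowed left jumps. Set
$$M=\frac{R+qR'-(1+q)\mathsf N}{1-q},\qquad G(q,g)=\binom{2N}N^{-1}\big\langle1,\,e^{tM}g^{-\#\{i:\,s_i\le j\}}\big\rangle,$$
where $\langle\cdot,\cdot\rangle$ is the bilinear sum over configurations. For $q\in[0,1)$ we have $G=\mathbb E_q\,g^{(\mathbf h(j,t)-j)/2}$. Hence
$$\pi_n(q)=\oint G(q,g)\frac{dg}{2\pi\mathrm i g^{n+1}}$$
is the analytic continuation of $\mathbb P_q(H^N=x_n)$ to $|q|<1$.

**Lemma 4.1.** *For $|q|<1$ we have $|\pi_n(q)|\le1$. If $f(x)=\int\hat f(k)e^{\mathrm ikx}dk$ belongs to $C_c^2$, then $|\sum_nf(x_n)\pi_n(q)|\le\|\hat f\|_1$.*

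*Proof.* For $|g|=1$ we have $R'=R^*$, and
$$M=\frac{R-R^*}2+\frac{1+q}{1-q}\Big(\frac{R+R^*}2-\mathsf N\Big).$$
The first term is skew-Hermitian. The matrix in parentheses is Hermitian, and it is nonpositive by diagonal dominance. Since $\operatorname{Re}\frac{1+q}{1-q}>0$, the matrix $e^{tM}$ is a contraction. Thus $|G|\le1$ for $|g|=1$, and both claims follow by Fourier inversion. ∎

### 4.2 Bethe vectors

For distinct $u_1,\dots,u_N$ set
$$\kappa_a=\frac{1+qu_a}{1+u_a},\qquad\alpha_{ab}=\frac{u_b-qu_a}{u_b-u_a},\qquad\Psi(s)=\sum_{\pi\in S_N}\prod_{i<k}\alpha_{\pi(i)\pi(k)}\prod_i\kappa_{\pi(i)}^{s_i}.$$
The Bethe equations are
$$\Gamma_a:=\kappa_a^{2N}\prod_{b\ne a}\frac{u_a-qu_b}{qu_a-u_b}=g,\qquad1\le a\le N. \tag{4.1}$$
They give $\Psi(s_2,\dots,s_N,s_1+2N)=g\Psi(s)$ and $M\Psi=E\Psi$, where
$$E=\sum_a\Big(\frac{qu_a}{1+qu_a}-\frac{u_a}{1+u_a}\Big).$$
The reflection $s\mapsto 2N+1-s$ of the sites transposes $M$. The reflected function $\widetilde\Psi$ is therefore a left eigenvector.

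The matrix $M$ is conjugate to a twisted XXZ Hamiltonian, and we quote two facts about its Bethe vectors [GMW, Ko]. The first is the norm formula
$$\langle\widetilde\Psi,\Psi\rangle=\prod_a\kappa_a^{2N+1}\prod_{a\ne b}\alpha_{ab}\;\det\Big[\frac{\partial\log\Gamma_a}{\partial\log\kappa_b}\Big]. \tag{4.2}$$
The second is that left and right Bethe vectors are orthogonal when their six-vertex transfer matrix eigenvalues differ. Up to a common factor, this eigenvalue is the polynomial
$$\frac{g(1+u)^{2N}\prod_a(qu-u_a)+(1+qu)^{2N}\prod_a(u-qu_a)}{\prod_a(u-u_a)}. \tag{4.3}$$

**Lemma 4.2.** *If (4.1) holds, then*
$$\langle1,\Psi\rangle=\prod_{l=0}^{N-1}(g-q^l)\prod_a\frac{\kappa_a}{\kappa_a-1}.$$

*Proof.* We claim that for any number $k$ of arbitrary variables and any $m\ge0$,
$$\sum_{1\le s_1<\dots<s_k\le m}\Psi(s)=\prod_a\frac{\kappa_a}{\kappa_a-1}\sum_{I\subset\{1,\dots,k\}}(-1)^{|I|}q^{\binom{|I|}2}\prod_{a\in I,\,b\notin I}\alpha_{ab}\prod_{b\notin I}\kappa_b^m. \tag{4.4}$$
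The sum of $\prod_{a\in I,b\notin I}\alpha_{ab}$ over $|I|=l$ is the $q$-binomial coefficient $\binom kl_q$ [Ma, III.1]. By the $q$-binomial theorem, both sides of (4.4) vanish for $m=0$ and $k\ge1$.

The partial fraction expansion of $\prod_b(u-qu_b)/(u-u_b)$, evaluated at $u=-1$, gives
$$\prod_b\kappa_b-1=\sum_b(\kappa_b-1)\prod_{a\neq b}\alpha_{ab}.$$
Apply this identity to the variables outside $I$. It shows that both sides of (4.4) satisfy the same recursion: their increment from $m-1$ to $m$ is the sum over $b$ of $\kappa_b^m\prod_{a\ne b}\alpha_{ab}$ times the same expression at $m-1$ with $u_b$ omitted. This proves (4.4).

Now let $k=N$ and $m=2N$. By (4.1),
$$\prod_{a\in I,\,b\notin I}\alpha_{ab}\prod_{b\notin I}\kappa_b^{2N}=g^{N-|I|}\prod_{a\in I,\,b\notin I}\alpha_{ba}.$$
The $q$-binomial theorem finishes the proof. ∎

Set $\theta=\langle1,\Psi\rangle^2/\langle\widetilde\Psi,\Psi\rangle$. Write $\Delta=\prod_{a<b}(u_b-u_a)$, $\Pi=\prod_{a,b}(u_a-qu_b)$, $\mathcal G=\det[\partial\log\Gamma_a/\partial u_b]$, and $(v;q)_m=\prod_{l=0}^{m-1}(1-vq^l)$. We have
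$$\prod_a\kappa_a^{2N}=g^N,\qquad \frac{\kappa_a}{(\kappa_a-1)^2}\frac{d\log\kappa_a}{du_a}=-\frac1{(1-q)u_a^2}.$$
Hence Lemma 4.2 and (4.2) give
$$\theta=\pm\frac{g^N(g^{-1};q)_N^2\,\Delta^2}{\Pi\,\mathcal G\,\prod_au_a}. \tag{4.5}$$
In this section, $\pm$ denotes a sign that depends only on $N$.

### 4.3 The Wronskian equation

In the variable $u=e^{2\varepsilon w}$ we have $W=4^{-N}u^{-N}(1+u)^{2N}$. Let $Q(u)=\prod_a(1-u_a/u)$, and let $P$ be a polynomial of degree at most $N$ with $P(0)=1$. Write
$$Q^+(u)=Q(u/q)=\prod_a(1-qu_a/u),\qquad P^-(u)=P(qu),\qquad\operatorname{Res}(Q,P)=\prod_aP(u_a).$$
Consider the equation
$$Q^+P^--gQP=zW. \tag{4.6}$$
Evaluating it at $u_a$ and at $qu_a$, and taking the ratio, gives (4.1).

We view (4.6) as a fixed point equation. Given a Laurent polynomial $Y$ with exponents in $[-N,N]$, factor
$$Y-zW=gQP \tag{4.7}$$
by assigning $N$ of the $2N$ roots to $Q$, and set $\Theta(Y)=Q^+P^-$. Then (4.6) says that $\Theta(Y)=Y$.

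**Lemma 4.3.** *Along the curve of solutions of (4.6), wherever the expressions are defined,*
$$\theta\,dg=-4^Ng^2(g^{-1};q)_{N+1}^2\,\frac{\operatorname{Res}(Q^+,P)}{\operatorname{Res}(Q,P)\det(1-D\Theta)}\,\frac{dz}{z^2}. \tag{4.8}$$

*Proof.* We may assume that the points $0,u_a,qu_a$ are distinct. This holds below for small $q\ne0$, and the case $q=0$ follows by continuity.

Put $\hat P=P/z$. Let $\mathrm{Jac}$ be the Jacobian of the coefficients of
$$u^N\big(Q^+\hat P^--gQ\hat P-W\big) \tag{4.9}$$
with respect to the coefficients of $(Q,\hat P)$. As new source coordinates take $u_a$, $\hat P(0)$ and $\hat P(qu_a)$. As new target coordinates take the values of (4.9) at $0,u_a,qu_a$. The motion of these evaluation points contributes nothing, because (4.9) vanishes identically at a solution. By Vandermonde's formula, the new Jacobian is $\pm\mathrm{Jac}\cdot\Delta^2\Pi\prod_au_a$.

The new target coordinates are
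$$(q^N-g)\hat P(0)\prod_a(-u_a)-4^{-N},$$
$$\hat P(qu_a)\prod_b(u_a-qu_b)-4^{-N}(1+u_a)^{2N},$$
$$-g\hat P(qu_a)\prod_b(qu_a-u_b)-4^{-N}(1+qu_a)^{2N}.$$
After $\hat P(qu_a)$ is eliminated with the second line, the third becomes $-4^{-N}(1+qu_a)^{2N}(1-g/\Gamma_a)$. Therefore
$$\mathrm{Jac}=\pm(q^N-g)\,\mathcal G\,\Delta^{-2}\prod_a4^{-N}(1+qu_a)^{2N}.$$
The first and third lines also give
$$\prod_au_a=\pm\frac{4^{-N}z}{q^N-g},\qquad\prod_a4^{-N}(1+qu_a)^{2N}=\pm(g/z)^N\,\Pi\operatorname{Res}(Q^+,P).$$

Let $\mathrm{Jac}_z$ and $\mathrm{Jac}_g$ be the Jacobians of (4.6) with respect to $(Q,P,z)$ and $(Q,P,g)$. Then $\mathrm{Jac}_z=\pm z^{N-1}\mathrm{Jac}$, and (4.5) becomes
$$\theta=\pm\frac{4^Ng^{2N+2}(g^{-1};q)_{N+1}^2\operatorname{Res}(Q^+,P)}{z^2\,\mathrm{Jac}_z}.$$
Cramer's rule gives $dg/\mathrm{Jac}_z=-dz/\mathrm{Jac}_g$. The Jacobian of $(Q,P,g)\mapsto gQP$ is the Sylvester determinant $\pm g^{2N}\operatorname{Res}(Q,P)$. Hence
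$$\mathrm{Jac}_g=\pm g^{2N}\operatorname{Res}(Q,P)\det(1-D\Theta),$$
which proves (4.8) up to a sign.

To find the sign, take $q=0$ and let $z\to0$ on the branch where all $u_a\to0$. Then $g=1-4^{-N}\binom{2N}Nz+O(z^2)$, both resultants tend to $1$, and $E\to0$. The eigenvalue $0$ of the TASEP generator is simple, with constant eigenvector. Thus $\theta\to\binom{2N}N$, and the sign is minus. ∎

**Proposition 4.4.** *For fixed $N$ and small $|q|$,*
$$\pi_n(q)=-\frac{4^N}{\binom{2N}N}\oint_{|z|=e^{-1}}\sum\frac{F}{\operatorname{Res}(Q,P)\det(1-D\Theta)}\,\frac{dz}{2\pi\mathrm iz^2}, \tag{4.10}$$
*where*
$$F=g^{1-n}(g^{-1};q)_{N+1}^2\operatorname{Res}(Q^+,P)\,e^{tE}\prod_a\kappa_a^{-j}.$$
*The sum runs over the $\binom{2N}N$ solutions of (4.6) that continue the factorizations of $1-zW$.*

*Proof.* First take $q=0$ and $|z|$ large. All roots of $1-zW$ are close to $-1$ and are analytic in $z^{-1/(2N)}$. On each branch, $g/z\to-4^{-N}$. Hence each large value of $g$ is taken by $\binom{2N}N$ such solutions, and large circles in $g$ and in $z$ lift to homologous cycles.

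At $q=0$ we have $\Delta\cdot\Psi=\det[u_a^{i-1}\kappa_a^{s_i}]$, and $\kappa_a^{2N}/g\to(-1)^{N-1}$ as $g\to\infty$. Multiply the entry $s$ of these vectors by $g^{-\sum s_i/(2N)}$. They then converge, up to sign, to $\det[\varpi_a^{s_i}]$, where $\{\varpi_a\}$ runs over the $N$-subsets of the roots of $\varpi^{2N}=(-1)^{N-1}$. The limits form a basis. Moreover, (4.3) equals $gP(u)$ at $q=0$, so it distinguishes the solutions.

Fix a large circle in $g$. For small $q$ the solutions persist, and their Bethe vectors remain a biorthogonal basis. Extend functions of $s$ by $f(s_2,\dots,s_N,s_1+2N)=gf(s)$. Shifting all coordinates by $-j$ sends $1$ to $g^{-\#\{i:\,s_i\le j\}}$ and multiplies $\Psi$ by $\prod_a\kappa_a^{-j}$. Thus
$$G=\binom{2N}N^{-1}\sum\theta\, e^{tE}\prod_a\kappa_a^{-j}.$$
Lemma 4.3 now gives (4.10) with a large circle in $z$.

It remains to shrink the circle. By the multivariate Cauchy formula, the sum in (4.10) on either circle equals
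$$\oint\sum\frac{F}{\operatorname{Res}(Q,P)}\prod_{i=-N}^N\frac{dY_i}{2\pi\mathrm i\,(Y-\Theta(Y))_i}.$$
Here the coefficients $Y_i$ run over a small torus around $Y=1$, and the sum is over all factorizations (4.7).

Choose the torus small, and then $q$ small. For $z$ between the two circles, the roots of $Y-zW$ stay in a compact subset of $\mathbb C\setminus\{0,-1\}$, and $\Theta(Y)-1=O(q)$. The only singularities of the summands are then the simple poles of $1/\operatorname{Res}(Q,P)$, where two roots meet. The sum is symmetric in the $2N$ roots, so these poles cancel. The expression is therefore analytic in $z$ between the circles. ∎

## 5. Proof of Theorem 3.3(a)

Let $|z|=e^{-1}$. A Laurent polynomial $Y$ near $1$ is a constant times $AB$, where $A$ and $B$ are polynomials in $u^{-1}$ and $u$ that are close to $1$ and have constant term $1$. For $\Theta(Y)$ the constant is $1$. We may therefore restrict $\Theta$ to $Y=AB$ without changing its fixed points or $\det(1-D\Theta)$. Put
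$$\psi=-\log(AB)=\sum_{r\ne0}\psi_ru^r.$$
The $\psi_r$ with $|r|\le N$ are coordinates. For $|r|>N$, $\psi_r$ is a polynomial in them that is homogeneous of weight $|r|$, when $\psi_l$ is given weight $|l|$.

Equation (4.7) now reads $1-e^\Lambda=gQP/(AB)$. Since $|e^\Lambda|<1$ on $|u|=1$, exactly $N$ roots lie inside the unit circle. A factorization is then the same as a state: the $\xi_i$ are the inner roots given to $P$, and the $\eta_i$ are the outer roots given to $Q$. In this section we write them in the variable $u$.

**Lemma 5.1.** *For $r\ge1$,*
$$\mu(u^r)=\sum_{Q(u)=0}u^r-r\psi_{-r},\qquad\mu(u^{-r})=r\psi_r-\sum_{P(u)=0}u^{-r}. \tag{5.1}$$
*Moreover, $g=e^{-2\varepsilon\mu(w)}$ and*
$$C_\sigma=\frac{\operatorname{Res}(A,P)\operatorname{Res}(Q,B)}{\operatorname{Res}(Q,P)\operatorname{Res}(A,B)}. \tag{5.2}$$

*Proof.* Formula (5.1) follows by integration by parts and the argument principle.

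Let $(Q_0,P_0,g_0)$ belong to the empty state, and put $Y_-=Q_0/A$ and $Y_+=P_0/B$. Then $1-e^\Lambda=g_0Y_-Y_+$ is the Wiener–Hopf factorization, so $\log g_0$ is the mean of $\varrho$ on the circle. Exchanging roots gives $g=g_0\prod_i\xi_i/\eta_i$, which is the formula for $g$.

The Fourier series of $\varrho$ shows that $e^S$ is the right side of (5.2) for the empty state. It also gives
$$e^{2h(\xi)}=g_0Y_+(\xi)^2,\qquad e^{2h(\eta)}=g_0Y_-(\eta)^2.$$
The resultant is multiplicative in each argument. Move the added roots slightly, expand, and let them return. The right side of (5.2) becomes
$$e^S\prod_i\frac{Y_-(\eta_i)Y_+(\xi_i)}{-\xi_iY_-'(\xi_i)\,\eta_iY_+'(\eta_i)}\cdot\frac{\prod_{i\ne k}(1-\eta_i/\eta_k)(1-\xi_i/\xi_k)}{\prod_{i,k}(1-\eta_i/\xi_k)(1-\xi_k/\eta_i)}.$$
With $\Lambda'$ the derivative in $w$, differentiating the factorization gives
$$\xi Y_-'(\xi)=-\frac{\Lambda'(\xi)}{2\varepsilon g_0Y_+(\xi)},\qquad \eta Y_+'(\eta)=-\frac{\Lambda'(\eta)}{2\varepsilon g_0Y_-(\eta)}.$$
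In the variable $w$, Cauchy's determinant formula turns the last ratio of products into $(-4)^{-d}\det[1/\sinh\varepsilon(\eta_i-\xi_k)]^2$. The result is (3.4). ∎

Set $c_r=q^r/(1-q^r)$. By (5.1), the map $\Theta$ is
$$\psi_r\mapsto q^{|r|}\big(\psi_r-\mu(u^{-r})/r\big).$$
Its fixed points are the solutions of
$$\psi_r=\Xi_r(\psi):=-c_{|r|}\,\mu(u^{-r})/r,\qquad1\le|r|\le N,$$
and $\det(1-D\Theta)=(q;q)_N^2\det(1-D\Xi)$.

At a fixed point, $A=Q^+$ and $B=P^-$. The argument principle gives
$$E=-\mu\Big(\frac u{1+u}\Big),\qquad\prod_a\kappa_a=e^{-\mu(\log(1+u))}.$$
The singularities at $u=-1$ cause no difficulty, since $\varrho$ vanishes there to order $2N$. Using the scaling of Section 2, with $x=x_n$, we obtain
$$g^{-n}e^{tE}\prod_a\kappa_a^{-j}=e^{\mu(\Phi)}.$$
By (5.1) and (5.2),
$$\frac{\operatorname{Res}(Q^+,P)}{\operatorname{Res}(Q,P)}=C_\sigma\exp\Big(-\sum_{r\ge1}\frac{c_r}r\mu(u^r)\mu(u^{-r})\Big).$$
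Also, modulo $q^{N+1}$,
$$\frac{g\,(g^{-1};q)_{N+1}^2}{(q;q)_N^2}\equiv4\sinh^2(\varepsilon\mu(w))\exp\Big(-2\sum_{r\ge1}\frac{c_r}r\big(e^{2\varepsilon r\mu(w)}-1\big)\Big).$$
Hence, modulo $q^{N+1}$, the summand of (4.10) together with its prefactor is the value of $2\varepsilon\Omega/\det(1-D\Xi)$ at the fixed point, where
$$\Omega=\omega_\sigma\exp\Big(-\sum_{r=1}^N\frac{c_r}r\Big[\mu(u^r)\mu(u^{-r})+2\big(e^{2\varepsilon r\mu(w)}-1\big)\Big]\Big).$$

The Lagrange–Good formula expresses $\Omega/\det(1-D\Xi)$ at the fixed point as
$$\sum_{k\ge0}\frac1{k!}\sum_{r_1,\dots,r_k}\frac{\partial^k}{\partial\psi_{r_1}\cdots\partial\psi_{r_k}}\big[\Omega\,\Xi_{r_1}\cdots\Xi_{r_k}\big]_{\psi=0}.$$
A term of this sum is $O(q^{\sum|r_i|})$. Modulo $q^{N+1}$, only derivatives of total weight at most $N$ occur. These derivatives do not see the $\psi_r$ with $|r|>N$, by homogeneity. So we may replace $\partial/\partial\psi_r$ by $\delta_{u^r}$. Comparing with (3.6), we find
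$$\pi_n(q)\equiv2\varepsilon\exp\Big(\sum_{r\ge1}\frac{c_r}r\mathcal D_{2\varepsilon r}\Big)\mathcal T^\varepsilon\pmod{q^{N+1}}. \tag{5.3}$$
By Lemma 4.1, every Taylor coefficient of $\pi_n$ has modulus at most $1$. This proves Theorem 3.3(a). ∎

## 6. Uniform estimates

In this section $\varepsilon=0$ is allowed and corresponds to $N=\infty$. The constants $c,C>0$ depend only on $\tau$, locally uniformly.

### 6.1 Removing the term linear in $p$

The term $pD_1$ of $\mathcal D_p$ would produce logarithmic divergences as $\varepsilon\to0$. It is a total derivative in $z$, and we remove it.

On a weight, $\delta_1$ acts as $z\,\partial/\partial z$. Integration by parts in (3.5) therefore shows that $\delta_1-1$ gives zero whenever the sum over states is single-valued in $z$. For $\varepsilon>0$ this holds if all inserted factors have period $\pi\mathrm i/\varepsilon$ in the roots. Put $w_\varepsilon=\sinh(2\varepsilon w)/(2\varepsilon)$, which has this period, and set
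$$\widetilde{\mathcal D}_p=\mathcal D_p-2p\,\partial_{w_\varepsilon}(\delta_1-1).$$
Then (5.3) remains true with $\widetilde{\mathcal D}$ in place of $\mathcal D$. At $\varepsilon=0$ we have $\widetilde{\mathcal D}_p=\sum_{n\ge3}p^nD_n/n!$.

With $e_p(w)=e^{pw}-1-pw$, we can write
$$\begin{aligned}\widetilde{\mathcal D}_p={}&\Big[\partial_{e^{pw}}\delta_{e_{-p}}-\partial_{e^{-pw}}\delta_{e_p}-p\,\partial_{e_p+e_{-p}}\delta_w+\partial_{e_p-e_{-p}+2p(w-w_\varepsilon)}\,\delta_1\Big]\\&-\Big[\partial_{e^{pw}}\partial_{e^{-pw}}+2e_p(\partial_w)+2p\,\partial_{w-w_\varepsilon}\Big].\end{aligned} \tag{6.1}$$

### 6.2 The roots

For $\operatorname{Re}\lambda>0$ define
$$V(\lambda)=\varepsilon^{-1}\sqrt{1-e^{-2\varepsilon^2\lambda}},\qquad w(\lambda)=\int_0^\lambda\frac{d\lambda'}{V(\lambda')},\qquad \mathcal V(\lambda)=\int_0^\lambda V(\lambda')\,d\lambda'.$$
Differentiation shows that $\tanh\varepsilon w(\lambda)=\varepsilon V(\lambda)$ and $\log W(w(\lambda))=\lambda$, and that
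$$\Phi(\pm w(\lambda))=\pm\tau\mathcal V(\lambda)\mp xw(\lambda)+\gamma\lambda.$$
The solutions of $zW=1$ are the points $\pm w(\lambda)$ with $e^{-\lambda}=z$ and $-\pi N<\operatorname{Im}\lambda\le\pi N$. We call $\lambda$ the *label* of such a root.

**Lemma 6.1.** *For $\frac12\le\operatorname{Re}\lambda\le\frac32$ and $|\operatorname{Im}\lambda|\le\pi N+1$, each of $|V|$, $|w|$ and $\operatorname{Re}w$ lies between $c|\lambda|^{1/2}$ and $C|\lambda|^{1/2}$. Moreover, $\operatorname{Re}\mathcal V\le C-c|\lambda|^{3/2}$.*

*Proof.* The function $(1-e^{-s})/s$ is bounded away from $0$ and $\infty$ for $0\le\operatorname{Re}s\le1$ and $|\operatorname{Im}s|\le\pi+1$. This gives the bounds on $|V|$ and the upper bound on $|w|$.

We have $|\arg V|<\pi/4$, $\varepsilon|V|\le\sqrt2$, and
$$4\varepsilon\operatorname{Re}w=\log\Big(1+\frac{4\varepsilon\operatorname{Re}V}{|1-\varepsilon V|^2}\Big).$$
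These give the lower bound on $\operatorname{Re}w$.

For $\lambda=a+\mathrm is$, the $s$-derivative of $\operatorname{Re}\mathcal V$ is $-\operatorname{Im}V$, and
$$\operatorname{Im}V=\frac{Ne^{-a/N}\sin(s/N)}{\operatorname{Re}V}.$$
This is nonnegative on $[0,\pi N]$, at least $c\sqrt s$ on $[1,\pi N/2]$, and bounded on $[\pi N,\pi N+1]$. Integrating in $s$ proves the last claim for $s\ge0$, and conjugation gives it for $s<0$. The case $\varepsilon=0$ follows by taking the limit. ∎

For a state $\sigma$, put $\Sigma=1+\sum|\lambda|^{3/2}$, where the sum is over its $2d$ labels. Labels on the same side are at least $2\pi$ apart. With Hölder's inequality, this gives
$$d\le C\Sigma^{2/5},\qquad\sum|\lambda|^{1/2}\le C\Sigma^{3/5},\qquad\sum_\sigma e^{-c\Sigma}\le C. \tag{6.2}$$

### 6.3 The main estimate

**Proposition 6.2.** *Let $y\ge1$ and $x\in\mathbb C$ with $|x|\le y$. Let $p_1,\dots,p_k$ be nonzero complex numbers with $|p_i|\ge2\varepsilon$ and $\sum|p_i|\le y$. Then*
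$$\big|\widetilde{\mathcal D}_{p_1}\cdots\widetilde{\mathcal D}_{p_k}\,\omega_\sigma\big|\le e^{Cy^3-c\Sigma}\,\big(Cy\,k^{8/3}\big)^k\prod_i|p_i|^2. \tag{6.3}$$

What matters later is that the exponent $8/3$ is smaller than $3$.

*Proof.* **Step 1: the weight.** On $I_\varepsilon$ use the norm
$$\|\varrho\|=\sup W^{-1/2}\big(|\varrho|+|\varrho'|+|\varrho''|\big).$$
There $W=\cos^{2N}(\varepsilon|w|)\le e^{-|w|^2/2}$. Since $N\ge4$,
$$\frac{W+|W'|+|W''|}{W^{1/2}}+\frac{|\Phi'|\,W^{1/2}}{y}\le C(1+|w|)^2e^{-|w|^2/8}. \tag{6.4}$$

Regard $\omega_\sigma$ as a function of the roots, the values of $\Lambda'$ at the roots, and $\varrho$. Call these data *admissible* if each label has moved by at most $1/2$, if $|\Lambda'|\ge c$ at the roots, and if $\|\varrho\|\le C$.

For admissible data, $h$ is bounded at the roots. Two integrations by parts give $|\hat\varrho(p)|\le C/(1+p^2)$ for real $p$, so $S$ is bounded. The entries of the determinant in (3.4) are bounded as well. Lemma 6.1, (6.2) and (6.4) then give
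$$|\omega_\sigma|\le\exp\big(-c\Sigma+Cy\Sigma^{3/5}\big). \tag{6.5}$$

**Step 2: the inserted factors.** Put $E_i=\exp\big(C_1|p_i|(y+\Sigma^{3/5})\big)$ with $C_1$ large. For admissible data,
$$|f|+|f'|\le(1+|w|)^3e^{|p_i||w|}\quad\text{implies}\quad|\mu(f)|\le C\Sigma E_i.$$
Recall also that $\mu(1)=0$, $|\mu(w)|\le C\Sigma^{3/5}$ and $2\varepsilon\le|p_i|$. It follows that the second bracket in (6.1) inserts a factor bounded by $C|p_i|^2\Sigma^2E_i^2$.

Each term of the first bracket inserts a factor bounded by $C|p_i|^3\Sigma E_i$, and applies one derivative $\delta_{\chi_i}$ with $\chi_i\in\{p_i^{-2}e_{\pm p_i},\,w,\,1\}$. In every case,
$$|\chi_i|+|\chi_i'|+|\chi_i''|\le C(1+|w|)^2e^{|p_i||w|}.$$

**Step 3: the derivatives.** Let $K$ be the set of indices for which a term of the first bracket is chosen. Put $\psi=\sum_{i\in K}v_i\chi_i$. We need the coefficient of $\prod_{i\in K}v_i$. We estimate it on the polydisk
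$$|v_i|\le\frac{c_1}{k^2\,\Sigma^{2/3}E_i},$$
with $c_1$ small.

On this polydisk, $|\psi|+|\psi'|\le Cc_1$ for $|w|\le C\Sigma^{1/3}$. The equation $\lambda'=\lambda-\psi(\pm w(\lambda'))$ for a moved label is therefore a contraction on $|\lambda'-\lambda|\le1/2$. At the moved roots, $|\Lambda'|=|\pm V+\psi'|\ge c$.

The function $\psi$ need not be small on all of $I_\varepsilon$. However, the required coefficient does not change if we replace $\varrho$ by its part of degree at most one in each $v_i$. This part is $\sum_{I\subset K}\varrho_I\prod_{i\in I}v_i$, where $\varrho_\emptyset=\log(1-zW)$ and, for $|I|=l\ge1$,
$$\varrho_I=-\sum_{m\ge1}m^{l-1}(zW)^m\prod_{i\in I}\chi_i .$$
Let $p_I=\sum_{i\in I}|p_i|$. We have
$$\sum_{m\ge1}m^{l+1}e^{-m}\le C^l\,l!,\qquad\sup_{s\ge0}(1+s)^{2l+2}e^{p_Is-s^2/8}\le C^l\,l!\,e^{4p_I^2},\qquad p_I^2\le yp_I.$$
With (6.4), these give $\|\varrho_I\|\le C^l\,l!^2\prod_{i\in I}E_i$. The replacement thus has norm at most
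$$C+\sum_{l\ge1}\binom kl\,l!^2\Big(\frac{Cc_1}{k^2}\Big)^l\le C.$$
The data are admissible and analytic on the polydisk. By Cauchy's estimate, the $i$-th derivative costs a factor of at most $Ck^2\Sigma^{2/3}E_i$.

**Step 4: conclusion.** The left side of (6.3) is at most
$$e^{-c\Sigma+Cy\Sigma^{3/5}}\prod_iC|p_i|^2E_i^2\big(\Sigma^2+k^2|p_i|\Sigma^{5/3}\big).$$
By the inequality of arithmetic and geometric means,
$$\prod_i\big(\Sigma^2+k^2|p_i|\Sigma^{5/3}\big)\le\big(\Sigma^2+ky\Sigma^{5/3}\big)^k\le\big(Cyk^{8/3}\big)^ke^{c\Sigma/4}.$$
Finally, $\prod_i E_i^2\le e^{Cy^2+Cy\Sigma^{3/5}}$ and $Cy\Sigma^{3/5}\le c\Sigma/4+Cy^{5/2}$. This proves (6.3). ∎

Define
$$U_k^\varepsilon(x;p)=\frac{\widetilde{\mathcal D}_{p_1}\cdots\widetilde{\mathcal D}_{p_k}\mathcal T^\varepsilon}{p_1^2\cdots p_k^2}.$$

**Corollary 6.3.**

(i) *Under the assumptions of Proposition 6.2, $|U_k^\varepsilon|\le e^{Cy^3}(Cyk^{8/3})^k$. The function $U_k^0$ is entire in $(x,p)$.*

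(ii) *As $\varepsilon\to0$, $U_k^\varepsilon\to U_k^0$ uniformly on compact subsets of $\mathbb R\times(0,\infty)^k$.*

(iii) *For bounded $x$ and $2\varepsilon\le p\le1$, we have $U_1^\varepsilon(x;p)=O(p)$.*

*Proof.* Part (i) follows from (6.2) and (6.3). The singularities at $p_i=0$ are removable.

For (ii), fix $z$ and the labels. The roots and the functions $\varrho_I$ of Step 3 converge as $\varepsilon\to0$. The integrals over $I_\varepsilon$ converge by (6.4), and the Riemann sum $S$ converges because $|\hat\varrho(p)|\le C/(1+p^2)$. Hence each term converges. The bound (6.3) dominates the sum over states and the integral over $z$.

For (iii), the terms of order $p^2$ in $\mu(e^{pw})\mu(e^{-pw})+2e_p(\mu(w))$ cancel. The second bracket in (6.1) therefore inserts a factor $O(p^3\Sigma^3E_1^2)$. The first bracket is already of order $p^3$. ∎

## 7. Proofs of the main results

### 7.1 Partial sums of the Taylor coefficients

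For $y\ge0$, let $2\varepsilon\, b^\varepsilon(x_n,y)$ be the sum of the Taylor coefficients of $\pi_n(q)$ of order at most $y/(2\varepsilon)$.

Let $\nu_\varepsilon$ be the measure on pairs $(m,p)\in\mathbb N\times2\varepsilon\mathbb N$ that gives mass $2\varepsilon p$ to $(m,p)$. Let $\nu_0$ be counting measure in $m$ times $p\,dp$ on $(0,\infty)$. Insert $c_r=\sum_{m\ge1}q^{mr}$ into (5.3). For $y\le2\varepsilon N$ we obtain
$$b^\varepsilon(x,y)=\sum_{k\ge0}\frac1{k!}\int_{\sum m_ip_i\le y}U_k^\varepsilon(x;p)\,d\nu_\varepsilon^{\otimes k}. \tag{7.1}$$
For $s>0$,
$$\int e^{-smp}\,d\nu_\varepsilon=\sum_{m\ge1}\frac{\varepsilon^2}{\sinh^2(\varepsilon sm)}\le\frac{\zeta(2)}{s^2}.$$
Taking $s=2k/y$ gives
$$\nu_\varepsilon^{\otimes k}\Big\{\sum m_ip_i\le y\Big\}\le(Cy^2/k^2)^k. \tag{7.2}$$
With $\bar y=1+|x|+y$, the $k$-th term of (7.1) is therefore at most $e^{C\bar y^3}(C\bar y^3k^{-1/3})^k$, uniformly in $\varepsilon$.

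Define $b^0$ by (7.1) with $\varepsilon=0$. The $\nu_\varepsilon$-mass of $\{mp\le y,\ m>m_0\}$ is at most $y^2/m_0$. Corollary 6.3 and dominated convergence show that $b^\varepsilon\to b^0$ for each $y$, locally uniformly in $x$. The functions $b^\varepsilon$ are also uniformly bounded on compact sets.

Rescaling $p$ gives
$$b^0(x,y)=\sum_{k\ge0}\frac{y^{2k}}{k!}\int_{\sum m_ip_i\le1}U^0_k(x;yp)\,d\nu_0^{\otimes k}.$$
Hence $b^0$ is entire, and
$$|b^0(x,y)|\le\exp\big(C(1+|x|+|y|)^9\big)\quad\text{on }\mathbb C^2. \tag{7.3}$$
Dirichlet's integral gives
$$\sum_{m\in\mathbb N^k}\int_{\sum m_ip_i\le y}\prod_i\frac{p_i^{n_i-1}\,dp_i}{n_i!}=\frac{y^{n_1+\dots+n_k}}{(n_1+\dots+n_k)!}\prod_i\frac{\zeta(n_i)}{n_i}.$$
Comparing with (3.1), we conclude that $b^0=b$.

### 7.2 Proof of Theorem 3.1

For $f\in C_c^2(\mathbb R)$ set
$$\mathcal B_f^\varepsilon(y)=2\varepsilon\sum_nf(x_n)b^\varepsilon(x_n,y),\qquad\mathcal B_f(y)=\int f(x)b(x,y)\,dx.$$
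Integrating the Taylor series term by term gives, for $\operatorname{Re}\beta>0$,
$$\sum_nf(x_n)\,\pi_n(e^{-2\varepsilon\beta})=\beta\int_0^\infty e^{-\beta y}\,\mathcal B_f^\varepsilon(y)\,dy. \tag{7.4}$$
By Lemma 4.1, the left side is bounded by $\|\hat f\|_1$. Plancherel's theorem on the line $\operatorname{Re}\beta=s$ then gives
$$\int_0^\infty e^{-2sy}\,|\mathcal B_f^\varepsilon(y)|^2\,dy\le\frac{\|\hat f\|_1^2}{2s}\qquad\text{for all }s>0. \tag{7.5}$$

By Section 7.1, $\mathcal B_f^\varepsilon\to\mathcal B_f$ pointwise, and boundedly on bounded intervals. By Fatou's lemma, $\mathcal B_f$ also satisfies (7.5). Now take $\beta=\sqrt L$. The bound (7.5) with $s=\beta/2$ controls the tail of the integral in (7.4), uniformly in $\varepsilon$. Theorem 2.1 therefore gives
$$\mathbb Ef(H_L)=\beta\int_0^\infty e^{-\beta y}\int f(x)\,b(x,y)\,dx\,dy. \tag{7.6}$$

It remains to prove polynomial growth. Fix $l\ge0$, $x_0\in\mathbb R$ and $y_0\ge0$, and take $m=l+\lceil C(1+|x_0|+y_0)^9\rceil$. Let $b_m$ be the Taylor polynomial of $b$ at $(x_0,y_0)$ of degree $m$ in each variable. By (7.3) and Cauchy's estimates with radius $10$,
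$$|b-b_m|\le1\quad\text{on }(x_0,y_0)+[0,1]^2.$$

Let $P_i$ be the orthonormal Jacobi polynomials for the weight $s^3(1-s)^3$ on $[0,1]$. Put
$$\phi_l(s)=\mathbf 1_{[0,1]}(s)\,s^3(1-s)^3\sum_{i\le m}P_i^{(l)}(0)P_i(s).$$
Then $\int\phi_lP=P^{(l)}(0)$ for every polynomial $P$ of degree at most $m$. The $C^2$ norm of $\phi_l$, and hence $\|\hat\phi_l\|_1$, grows polynomially in $m$. We have
$$\partial_x^lb(x_0,y_0)=\iint\phi_l(x-x_0)\,\phi_0(y-y_0)\,b_m(x,y)\,dx\,dy.$$
Replacing $b_m$ by $b$ changes the integral by at most a polynomial in $m$. The new integral is bounded by a polynomial in $m$, by the Cauchy–Schwarz inequality and (7.5) with $s=1/(1+y_0)$.

Thus $b$ and all its $x$-derivatives grow at most polynomially on $\mathbb R\times[0,\infty)$. Fubini's theorem in (7.6) gives (3.2), and differentiation under the integral shows that $f_L$ is smooth. ∎

### 7.3 Proof of Corollary 3.2

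The expansion follows from (3.2) by Watson's lemma. By (3.1), $a_1=a_2=0$ and $a_3=\frac13\zeta(3)D_3\mathcal T$.

From the form of $\Phi$,
$$\partial_w=-\partial_x,\qquad\partial_{w^2}=2\partial_\gamma,\qquad\partial_{w^3}=3\partial_\tau.$$
As in Section 6.1, $\delta_1\mathcal T=\mathcal T$. To first order in $s$, the deformations $\psi=sw$ and $\psi=sw^2$ are removed by the substitutions $w'=w+s$ and $w'=(1+s)w$. Both substitutions leave $C_\sigma$ unchanged. The second multiplies $\mu(w)^2$ by $1-2s$. Hence
$$\delta_w\omega_\sigma=-\mu(\Phi')\,\omega_\sigma,\qquad\delta_{w^2}\omega_\sigma=-\big(2+\mu(w\Phi')\big)\omega_\sigma.$$
The bounds of Steps 1–3 of Proposition 6.2 justify summing these identities and differentiating term by term. We get
$$\delta_w\mathcal T=(\gamma\partial_x-2\tau\partial_\gamma)a_0,\qquad\delta_{w^2}\mathcal T=-(2+x\partial_x+2\gamma\partial_\gamma+3\tau\partial_\tau)a_0.$$
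Substituting into the formula for $D_3$ gives (3.3). ∎

### 7.4 Proof of Theorem 3.3(b) and (c)

Let $x$ be bounded and $y\le1$. By (7.2) and Corollary 6.3, the term $k=1$ of (7.1) is $O(y^3)$, and the terms with $k\ge2$ sum to $O(y^4)$. Hence, uniformly in $N$,
$$|b^\varepsilon(x,y)-b^\varepsilon(x,0)|\le Cy^3,\qquad0\le y\le1. \tag{7.7}$$

For (b), summation by parts gives
$$\frac{\pi_n(q)}{2\varepsilon}=(1-q)\sum_{l\ge0}q^l\,b^\varepsilon(x_n,2\varepsilon l).$$
Use (7.7) for $l\le1/(2\varepsilon)$. For larger $l$, use $|2\varepsilon b^\varepsilon(x_n,2\varepsilon l)|\le l+1$, which follows from Lemma 4.1. The result is $b^\varepsilon(x_n,0)+O(\varepsilon^3)$. Since $b^\varepsilon(x_n,0)=\pi_n(0)/(2\varepsilon)=a_0(x_n)+o(1)$, this proves (b).

For (c), put $\beta=|\log q|/(2\varepsilon)$. The claim is trivial for $\beta\le1$. For $\beta>1$, (7.4) gives
$$\mathbb E_qf(H^N)-\mathbb E_0f(H^N)=\beta\int_0^\infty e^{-\beta y}\big(\mathcal B_f^\varepsilon(y)-\mathcal B_f^\varepsilon(0)\big)\,dy.$$
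The part $y\le1$ is $O(\beta^{-3})$ by (7.7). The part $y\ge1$ is $O(\beta e^{-\beta/2})$, by (7.5) with $s=1/2$ and the bound $|\mathcal B^\varepsilon_f(0)|\le\|f\|_\infty$. ∎
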